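\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{introtheorem}{Theorem A}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Sp}{\mathfrak{S}}
\newcommand{\dA}{\,\mathrm{dA}}

\begin{document}
\title{SFT compactness without genus bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the genus, the number of ends, and the number of singular points of a simple pseudo-holomorphic curve in a manifold with non-degenerate cylindrical ends are bounded in terms of its energy. This holds in every dimension, needs no genericity of the almost complex structure, and is uniform under neck-stretching. For simple curves, it removes the genus hypothesis from the compactness theorem of Symplectic Field Theory. The proof controls the rate at which nearby sheets of a curve can approach one another.
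\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Gromov's compactness theorem \cite{Gr85} and its extension to Symplectic Field Theory (SFT) \cite{BEHWZ03,CM05} assume a bound on energy and a bound on topology. The first usually comes from Stokes' theorem, while the second is imposed. Fish \cite{Fi11} showed that, locally in the target, the only topological quantity which need be bounded is the genus. Branched covers show that this last hypothesis cannot be dropped in general. Locally it cannot be dropped even for embedded curves: in the bidisk, the curves $z^2=\epsilon\,p(w)$ have bounded area and arbitrarily large genus when $p$ is a suitable polynomial and $\epsilon$ is small.

This leaves the global question of whether the energy of a \emph{simple} curve bounds its genus. In dimension four one has the adjunction formula. For punctured curves, its relative version combines with Taubes' compactness theorem for currents \cite{Ta98} to give the genus bounds on which embedded contact homology rests \cite{Hu02,Hu14}. In higher dimensions, Doan and Walpuski \cite{DW21} studied the question for closed curves, and obtained a bound for Calabi--Yau classes and generic $J$ in dimension six. Recently Zhang \cite{Zh26a} bounded the genus of a closed simple curve in any compact almost Hermitian manifold by a quadratic function of its area.

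In the non-compact and degenerating targets which motivated \cite{Fi11}, the area is infinite or unbounded. Moreover, along arbitrarily long necks a simple curve may be close to a multiple of an orbit cylinder, which is the situation of the local counterexample. The purpose of this article is to show that energy bounds topology in these targets too.

\subsection{Statement of main result}
The following is a consequence of Theorem \ref{thm:Main} below. Cylindrical almost complex structures and Hofer energy are as in \cite{BEHWZ03}.

\begin{introtheorem}
Let $M$ be a symplectization or a completed symplectic cobordism, of any dimension, with non-degenerate stable Hamiltonian ends. Let $J$ be a compatible almost complex structure which is cylindrical on the ends. For each $E$ there is an $N$ with the following property. If $u:S\to M$ is a proper simple $J$-curve of Hofer energy at most $E$, then $S$ is a closed Riemann surface with finitely many punctures, and
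\[
\operatorname{Genus}(S)+\#\{\text{punctures}\}+\#\{\text{singular points of }u\}\le N .
\]
If $M$, which may be closed, is stretched along a non-degenerate stable hypersurface, then $N$ can be taken independent of the length of the neck.
\end{introtheorem}

Consequently, in these settings the compactness theorems of \cite[Section 10]{BEHWZ03} apply to every sequence of simple curves of bounded energy, with no hypothesis on the domains. Note that $S$ is not assumed to have finite topology. That it does is part of the conclusion.

\textbf{Example 1.} In the symplectization of a non-degenerate contact manifold, fix a finite collection of Reeb orbits. The simple curves with these positive ends have bounded energy, so only finitely many topological types occur among them. The case of contact five-manifolds is of particular interest. There the Fredholm index is independent of the genus, so transversality gives no bound even for generic $J$. By Theorem A, a count of such curves over all genera involves only finitely many genera.

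\textbf{Example 2.} Stretch a closed symplectic manifold along a non-degenerate hypersurface of contact type, and consider simple curves in a fixed homology class. In the cylindrical metric their areas may grow with the length of the neck, and then so does the bound of \cite{Zh26a}. Their energies are bounded, however. Hence their genera are bounded, and a subsequence converges to a holomorphic building.

Theorem A has two limitations. The proof is by compactness, so $N$ is not explicit. Also, we use non-degeneracy, and we make no claim about Morse--Bott ends or about the feral curves of \cite{FH23}.

\subsection{Proof outline}
Outside a bounded ``thick'' region, a curve of bounded energy lies in thin tubes around orbit cylinders. We divide it there into \emph{clusters} of sheets, and measure a cluster by the diameter of its fibers. Two mechanisms then alternate.

The first acts along the necks. The logarithm of the diameter of a cluster is coarsely convex. If its slope is bounded, then after finitely many cuts of the neck the cluster falls apart into separated clusters with fewer sheets.

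The second acts on the thick region. On the product of the curve with itself we consider the map to secant directions, regularized so that it does not see distances below a level $\epsilon$. Its mass is bounded as soon as every cluster has diameter at most $\epsilon$, because pairs of separated clusters contribute only bounded boundary terms. On the other hand, a cluster which shrinks infinitely fast produces infinite mass. So the \emph{largest} remaining cluster has bounded slope, and it can be split. After finitely many repetitions each cluster is a single sheet. We may then let $\epsilon\to0$, and the mass bounds the topology.

The use of secants to bound the genus of closed almost complex curves is due to Zhang \cite{Zh26a,Zh26b}. What we add is the regularization, the boundary estimate, and the analysis of necks without a genus bound. The last of these borrows several ideas. Centering a multi-sheeted surface at its average comes from Almgren \cite{Alm00} and Chang \cite{Ch88}; see also \cite{DSS20}. We use a three-annulus lemma in the manner of Simon \cite{Sim85}, a Carleman inequality in the manner of Agmon and Nirenberg \cite{AN67}, and decay estimates modeled on those of Hofer, Wysocki and Zehnder \cite{HWZ96}. Differences of sheets which are already known to be half-cylinders were analyzed by Siefring \cite{Si08}.

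\section{Preliminaries}

Let $V$ be a closed $(2n-1)$-manifold with a stable Hamiltonian structure $(\lambda,\omega)$. We always assume that all closed Reeb orbits, including multiple covers, are non-degenerate. A \emph{cylindrical structure} on $\R\times V$ is a translation invariant $J$ which takes $\partial_s$ to the Reeb field and restricts to an $\omega$-compatible complex structure on $\ker\lambda$. It comes with the metric $ds^2+\lambda^2+\omega(\cdot,J\cdot)$.

\begin{definition}[admissible targets]
A sequence $(M_k,J_k,g_k)$ of almost Hermitian manifolds without boundary is \emph{admissible} if each $M_k$ is the union, along their boundaries, of a fixed compact manifold $W$ (possibly empty) and finitely many cylinders $I_k\times V$. The closed intervals $I_k$ are arbitrary and may be unbounded. The manifolds $V$ and their cylindrical structures are fixed, and the $(J_k,g_k)$ converge in $C^\infty$ on $W$.
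\end{definition}

\begin{definition}[simple curves and energy]
Let $S$ be a Riemann surface without boundary, of arbitrary topology, and let $u:S\to M_k$ be a proper $J_k$-curve. A point $p\in S$ is \emph{singular} if $du(p)=0$ or $u^{-1}(u(p))\ne\{p\}$. We call $u$ \emph{simple} if its singular points do not accumulate. Its \emph{energy} is
\[
E(u)=\Area\big(u^{-1}(W)\big)+\int_{u^{-1}(M_k\setminus W)}u^*\omega+\sup_s\Area\big(u^{-1}([s,s+1]\times V)\big).
\]
\end{definition}

In the settings of Theorem A, the energy is at most a constant multiple of the Hofer energy. We fix $E$, and consider only curves of energy at most $E$. The letters $C$ and $c$ denote positive constants independent of $k$. Functions on a curve are integrated against its area form $\mathrm{dA}$. If $I$ is an interval, then $I_d$ is obtained by removing length $d$ from each finite end.

Since $J$-curves have bounded mean curvature, the monotonicity formula gives
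\begin{equation}\label{eq:mono}
cr^2\le\Area\big(u^{-1}(B_r(u(p)))\big)\le Cr^2\qquad(r\le1).
\end{equation}
We also use the following consequence of the Federer--Fleming compactness theorem and the regularity theorem of \cite{DSS20}; compare \cite{DW21}.

\begin{proposition}[compactness of cycles]\label{prop:cycles}
If $J_k\to J$ in $C^\infty_{loc}$, then every sequence of proper $J_k$-curves of locally bounded area has a subsequence which converges, as currents and locally in Hausdorff distance, to a locally finite sum of proper simple $J$-curves with positive integer multiplicities.
\end{proposition}

Near an embedded Reeb orbit of period $T$, choose coordinates $(t,z)\in\R/T\mathbb Z\times\C^{n-1}$ so that along $z=0$ the Reeb field is $\partial_t$ and $(\ker\lambda,J,\omega)=(\C^{n-1},i,\omega_0)$. The linearized flow is $\dot z=iQ(t)z$ with $Q$ real symmetric. We call the corresponding neighborhood of the orbit cylinder a \emph{tube}, and always work in its universal cover. Put $w=s+it$ and
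\[
\nabla y=dy-iQy\,dt,\qquad \mathbf L=\partial_s+i\partial_t+Q .
\]
The connection $\nabla$ is flat and preserves $\omega_0$. If $\varphi$ is a real one-form on the $w$-plane, then $\cD=\nabla+i\varphi$ also preserves $\omega_0$. Writing $\mathcal F$ for its curvature, every $\C^{n-1}$-valued function $Y$ on a curve in the tube satisfies
\begin{equation}\label{eq:stokes}
d\big(\omega_0(Y,\cD Y)\big)=\big(|(\cD Y)^{1,0}|^2-|(\cD Y)^{0,1}|^2\big)\dA+\omega_0(Y,\mathcal FY).
\end{equation}

In the next definitions $P$ is a multiple of $T$, and $\epsilon_0\ll\epsilon_1$ are small constants depending on $P$, $E$ and the tube.

\begin{definition}[cluster]
Lift to the universal cover the part of a simple curve which lies in a tube and has $s\in I$. A \emph{cluster} over $I$ is an open and closed subset $A$ of the lifted surface which is invariant under $t\mapsto t+P$, on which $|z|\le\epsilon_0$, and for which the proper map $w:A\to I\times\R$ has degree $m\ge1$. We define
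\[
D(s)=\max\{|z(p)-z(q)|:\ p,q\in A,\ w(p)=w(q)\in s+i\R\},
\]
and $D(I')=\sup_{I'}D$. For a function $y$ on $A$, we let $\langle y\rangle(w)$ be $1/m$ times the signed sum of $y$ over a regular fiber. We let $\Sp$ be the spectrum of $i\partial_t+Q$ on functions of period $m!P$.
\end{definition}

The set $\Sp$ is discrete and omits $0$. The function $D$ is upper semi-continuous. If $m\ge2$, then $D(I')>0$ for every subinterval $I'$, because the curve is simple.

\begin{definition}[center]
A \emph{center} over $I$ is a $P$-periodic map $f:I\times\R\to\C^{n-1}$ with $J$-holomorphic graph and $\|f\|_{C^4}\le\epsilon_1$. It has \emph{width} $\eta$ for $A$ if $|z-f(w)|\le\eta$ on $A$ and $\|f\|_{C^4}\le\epsilon_1-\sqrt\eta$.
\end{definition}

Given a center, we write $y=z-f(w)$. Since $\{y=0\}$ is $J$-invariant, Taylor expansion of $J$ shows that on any $J$-curve
\begin{equation}\label{eq:structure}
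\begin{aligned}
dw\circ j&=j_f\,dw+O(|y|+|dy|),\\
dy\circ j&=I_f\,dy+(q_fy)\,dw+O(|y|^2+|y||dy|).
\end{aligned}
\end{equation}
Here $j_f$ and $I_f$ are complex structures, and $j_f,I_f,q_f$ depend only on $w$ and the one-jet of $f$. For $f=0$ we have $j_f=i$ and $I_f=i$, and the leading terms say that $dw$ and $\nabla y$ are complex linear. We also have
\begin{equation}\label{eq:jac}
ds\wedge dt\ge(c-C|dy|^2)\dA .
\end{equation}
Suppose that $|y|\le\eta\le r\le1$ over a disk $B_{2r}$ of the $w$-plane. By \eqref{eq:mono} the area over $B_{2r}$ is at most $Cr^2$. By \eqref{eq:structure} we have $y^*\omega_0\ge(c|dy|^2-C|y|^2)\dA$. Stokes' theorem with a cut-off function then gives
\begin{equation}\label{eq:cacc}
\int_{A|_{B_r}}|dy|^2\le C\eta^2 .
\end{equation}

\begin{lemma}[low degree]\label{lem:degree}
Consider a simple $J$-curve in $\{|z|\le\epsilon_0\}$ which is proper over $I\times\R$ and satisfies \eqref{eq:mono}. If it has a point over $I_{1/2}$, then its degree is positive. If its degree is one, then over $I_{1/2}$ it is the graph of a map with $C^4$ norm at most $C\epsilon_0$.
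\end{lemma}
\begin{proof}
By \eqref{eq:cacc} with $f=0$, the integral of a fixed cut-off function $\chi(w)$ over a curve of degree $m$ is $m\int\chi+O(\epsilon_0)$. The first claim now follows from \eqref{eq:mono}. The second follows from Allard's theorem \cite{Al72} and elliptic estimates.
\end{proof}

\begin{lemma}[rescaling]\label{lem:rescale}
Let $A_k$ be clusters of fixed degree $m$ and fixed period, with centers $f_k$. Let $r_k\le1$ and $\delta_k/r_k\to0$, and put $\hat w=(w-w_k)/r_k$ and $\hat y=y/\delta_k$. Suppose $\hat y$ is locally uniformly bounded over a domain $U$ of the $\hat w$-plane. Then a subsequence converges to a cycle of degree $m$ whose components are finite branched covers of $U$. If $r_k\to0$, the limit is holomorphic for a constant product complex structure. If $r_k=1$, $w_k\in\R$ and $f_k\to0$, then $d\hat w$ and $\nabla\hat y$ are complex linear on the limit.
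\end{lemma}
\begin{proof}
The rescaled areas are locally bounded by \eqref{eq:cacc}. After rescaling, the error terms in \eqref{eq:structure} tend to zero and $q_f$ is multiplied by $r_k$. So the rescaled structures subconverge to one for which $\hat w$ is holomorphic and the fibers are complex vector spaces. Apply Proposition \ref{prop:cycles}. No component lies in a fiber, since it would be compact.
\end{proof}

\begin{lemma}[mean value inequality]\label{lem:mean}
If $|y|\le\eta\le r\le1$ over $B_{2r}$, then
\[
\sup_{A|_{B_r}}|y|\le Cr^{-2}\int_{A|_{B_{2r}}}|y|+C\eta^2/r .
\]
\end{lemma}
\begin{proof}
Suppose this fails with $C=k\to\infty$. Let $d$ be the distance from $w$ to $\partial B_{2r}$. Choose a point maximizing $d^2|y|$, and let $\delta=|y|$ there. At this point $d^2\delta>k(\int|y|+\eta^2r)$, so $\delta/d\to0$. On the disk of radius $d/2$ about it we have $|y|\le4\delta$. Rescale by $d/2$ and $\delta$. The limit has a point with $|\hat y|=1$, and yet $\int|\hat y|\,d\hat s\wedge d\hat t=0$. This is impossible for a branched cover.
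\end{proof}

\section{Energy bounds topology}

\begin{theorem}\label{thm:Main}
Let $(M_k,J_k,g_k)$ be admissible, and let $u_k:S_k\to M_k$ be proper simple curves with $E(u_k)\le E$. Then, after passing to a subsequence, each $S_k$ is a closed Riemann surface with finitely many punctures. Furthermore the genus and the numbers of components, punctures and singular points are bounded independently of $k$.
\end{theorem}

Theorem A follows by applying this to a hypothetical sequence of counterexamples. In Sections \ref{sec:necks} and \ref{sec:mass} we state the results we need about necks and about the thick region. In Section \ref{sec:main} we use them to prove Theorem \ref{thm:Main}. The longer proofs are deferred to Section \ref{sec:proofs}.

\subsection{Clusters over long necks}\label{sec:necks}
We first need centers whose distance to a cluster is comparable to the diameter of that cluster.

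\begin{proposition}[centering]\label{prop:center}
There is an $\alpha>0$ with the following property. Let $f$ be a center of width $\eta$ over an interval $I$ of length at least one, and put $r=\eta^\alpha$. Then there is a center $f'$ over $I_r$ such that
\begin{enumerate}
\item $\|f'-f\|_{C^4}\le\eta^{3/4}$,
\item the $L^1$ norm of $\langle z\rangle-f'$ on each unit disk is at most $\eta^{7/4}$,
\item $|z-f'(w)|\le C\,D([s-r,s+r])+\eta^{7/4}$ on $A$.
\end{enumerate}
\end{proposition}

\begin{corollary}\label{cor:center}
Let $A$ have degree at least two over an interval $I$ of length at least three, and let $\eta_0=\sup_A|z|$.
\begin{enumerate}
\item There is a center of some width $\eta$ over an interval $I^*\supset I_{1/2}$ such that $D(I^*_d)>\eta^{3/2}$, where $d=1/|\log\eta|$.
\item There is a center $f$ over $I_1$ of width $CD(I)$, with $\|f\|_{C^4}\le C\eta_0^{3/4}$ and
\[
|z-f|\le CD([s-1,s+1])+D(I)^{7/6},
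\]
for which the $L^1$ norm of $\langle z\rangle-f$ on unit disks is at most $D(I)^{7/6}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Start from the center $0$, which has width $\eta_0$. If the inequality in (1) fails for the current center and interval, then Proposition \ref{prop:center} gives a center of width $\eta^{4/3}$ over that interval shortened by $2d$. Repeat. The total shortening is at most $C/|\log\eta_0|$, and the process stops because $D(I_1)>0$. This proves (1). One more application of Proposition \ref{prop:center} gives (2).
\end{proof}

We now consider sequences, and often omit the index $k$. A sequence of intervals is \emph{long} if the lengths are infinite or tend to infinity. A \emph{neck cluster} is a sequence of clusters of fixed degree and period, over long intervals $I$, on which
\begin{equation}\label{eq:decay}
|z|\le Ce^{-c\dist(s,\partial I)} .
\end{equation}
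To \emph{trim} is to pass to a subsequence and replace $I$ by $I_R$ for a fixed $R$. This makes $|z|$ as small as we wish. To \emph{cut} is to pass to a subsequence, divide $I$ at a fixed number of points into long intervals, and trim these.

\begin{definition}[falling, rising, tame]
A neck cluster is \emph{$\mu$-falling} if there are $C$ and $L$ such that
\[
e^{\mu s'}D(s')\le Ce^{\mu s}D([s,s+L])
\]
whenever $[s,s+L]\subset I$ and $s'\ge s$. It is \emph{$\mu$-rising} if this holds for $s'\le s+L$ instead. It is \emph{tame} if it is $\mu_-$-falling and $\mu_+$-rising for some $\mu_-$ and $\mu_+$. It is \emph{steep} if it is $\mu$-falling or $(-\mu)$-rising for some $\mu>0$.
\end{definition}

These properties pass to subintervals.

\begin{lemma}[three annuli]\label{lem:three}
For each $\mu\notin\Sp$ there are $L,\epsilon>0$ such that, if $|z|\le\epsilon$ over $[s-L,s+L]$, then
\[
e^{\mu s}D(s)\le\tfrac12\sup_{|s'-s|\le L}e^{\mu s'}D(s').
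\]
The same holds with $D(s)$ replaced by the maximum of $|z|$ at height $s$.
\end{lemma}
\begin{proof}
Take counterexamples with $s=0$, $L_k\to\infty$ and $\epsilon_k\to0$, and put $\delta_k=D(0)$. Apply Corollary \ref{cor:center} on intervals $I$ which exhaust $\R$ so slowly that $D(I)^{7/6}=o(\delta_k)$. Lemma \ref{lem:rescale} gives a limit on which $Y=e^{\mu s}\hat y$ is bounded and not identically zero. For the flat connection $\cD=\nabla+i\mu\,dt$, the form $\cD Y=e^{\mu s}(\nabla\hat y+\mu\hat y\,dw)$ is complex linear. So \eqref{eq:stokes}, integrated over one period, gives
\[
\int\chi(s)^2|\cD Y|^2\le C\int\chi'(s)^2\,ds
\]
for every compactly supported $\chi$. Hence $\cD Y=0$. The limit therefore consists of at most $m$ graphs $Y=e(t)$ with $i\dot e+Qe=\mu e$. These are permuted by translation by $P$, so $\mu\in\Sp$, a contradiction. For the last statement, argue in the same way with the center $0$.
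\end{proof}

Let $g_j$ be the maximum of $e^{\mu s}D$ on the $j$-th block of length $L$. The lemma gives $g_j\le\frac12\max(g_{j-1},g_{j+1})$, so the $g_j$ first decrease and then increase, in both cases geometrically. Thus for each $\mu\notin\Sp$ a trimmed neck cluster has a \emph{turning point}, possibly at an end of $I$. The cluster is $\mu$-falling to the left of this point and $\mu$-rising to the right. Cutting at the turning points for a pair of values $\pm\mu$, we find:
\begin{equation}\label{eq:dichotomy}
\text{after cutting, every neck cluster is tame or steep.}
\end{equation}

The next result says that a steep cluster cannot keep accelerating.

\begin{proposition}[finite rate of decay]\label{prop:rate}
Let $A$ be a steep neck cluster of degree at least two. Suppose that $\liminf_kD(I_R)/D(I)>0$ for every $R$. Then $A$ is tame after trimming.
\end{proposition}

\begin{definition}[separated]
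Neck clusters $A$ and $A'$ in the same tube are \emph{separated} if over each subinterval of length six there are a center $f$ and a number $\delta>0$ with $|z-f|\le C\delta$ on $A\cup A'$ and $\dist(A,A')\ge\delta$. Here $C$ is independent of $k$ and of the subinterval.
\end{definition}

\begin{proposition}[splitting]\label{prop:split}
After cutting, a tame neck cluster of degree at least two is, over each of the resulting intervals, a disjoint union of two or more pairwise separated neck clusters.
\end{proposition}

\subsection{The secant mass}\label{sec:mass}
Over $M\times M$ consider the Hermitian bundle with fiber $T_xM\oplus\C$ at $(x,x')$, with the unitary connection $\widetilde\nabla$ obtained from the complex linear part of the Levi-Civita connection. Define
\[
\sigma(x,x')=\big(\zeta\exp_x^{-1}x',\ 1-\zeta\big),
\]
where $\zeta$ is a cut-off function of $\dist(x,x')$ which equals one near the diagonal. Then $|\sigma|$ is comparable to $\min(1,\dist(x,x'))$. On the diagonal $\widetilde\nabla\sigma(\xi,\xi')=\xi'-\xi$ is complex linear, so $|(\widetilde\nabla\sigma)^{0,1}|\le C|\sigma|$. Let $\Omega$ be the Hermitian two-form of $M\times M$. For $0<\epsilon\le1$ put
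\[
\rho=|\sigma|^2+\epsilon^2,\qquad\beta=\rho^{-1}\langle i\sigma,\widetilde\nabla\sigma\rangle,\qquad\Theta_\epsilon=d\beta+K\Omega ,
\]
where $\langle\cdot,\cdot\rangle$ is the real inner product.

\begin{lemma}\label{lem:positive}
There is a $K$, independent of $k$ and $\epsilon$, for which the pull-back of $\Theta_\epsilon\wedge\Theta_\epsilon$ by $u\times u$ is non-negative for every $J$-curve $u$.
\end{lemma}
\begin{proof}
Let $N$ be the component of $\rho^{-1/2}(\widetilde\nabla\sigma,0)$ orthogonal to the complex line spanned by $(\sigma,\epsilon)$. Then $d\beta(\xi,\xi')=2\langle iN\xi,N\xi'\rangle$ up to a bounded curvature term. Hence
\[
d\beta(\xi,J\xi)\ge2|N^{1,0}\xi|^2-2|N^{0,1}\xi|^2-C|\xi|^2\ge-C|\xi|^2 .
\]
So for large $K$ the $(1,1)$-part of $\Theta=\Theta_\epsilon$ is positive. On a complex surface we then have $\Theta^2=(\Theta^{1,1})^2+2\,\Theta^{2,0}\wedge\Theta^{0,2}\ge0$.
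\end{proof}

For $\Sigma\subset S$ we call $\int_{\Sigma\times\Sigma}\Theta_\epsilon^2$ the \emph{mass of $\Sigma$ at level $\epsilon$}.

\begin{proposition}[propagation of smallness]\label{prop:doubling}
Let $A_k$ be clusters of $u_k$ of fixed period and fixed degree at least two, over translates of a fixed compact interval $I$. Let $I'\subset I_3$ be a unit interval with $D(I')\le\epsilon_k\le1$. Suppose the mass of $u_k^{-1}(I\times V)$ is uniformly bounded at all levels in $[\epsilon_k,1]$. Then $D(I_3)\le C\epsilon_k$.
\end{proposition}

We now describe when the mass is bounded. Pass to a subsequence, and absorb into $W$ the cylinders of bounded length.

\begin{definition}[decomposition]
A \emph{decomposition} of a subsequence of the $u_k$ consists of a fixed positive number of marked heights in each cylinder, including its finite ends, for which the complementary intervals are long. Over each of these intervals, after trimming, $u_k$ is required to lie in disjoint tubes, and its lift in each tube is partitioned into pairwise separated neck clusters. The \emph{thick region} $\cK(R)$ is the union of $W$ and the $R$-neighborhoods of the marked heights.
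\end{definition}

\begin{proposition}[mass bound]\label{prop:mass}
Fix a decomposition and a large $R$. If every cluster satisfies $D(I_{R-4})\le\epsilon$, then the mass of $u_k^{-1}(\cK(R))$ at level $\epsilon$ is at most a constant independent of $k$ and $\epsilon$.
\end{proposition}

\begin{proposition}[mass bounds topology]\label{prop:topology}
If there is a decomposition in which every cluster has degree one, then the conclusion of Theorem \ref{thm:Main} holds.
\end{proposition}

\subsection{Resolving the clusters}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
We first construct a decomposition. Suppose the $\omega$-energies of a sequence of curves over $(-2,2)$ tend to zero. Then each limit given by Proposition \ref{prop:cycles} is tangent to $\partial_s$ and the Reeb field, so it consists of cylinders over orbits of period at most $E$. There are finitely many such orbits. Hence for any choice of thin tubes around them there is an $\hbar>0$ with the following property: a curve with $\omega$-energy less than $\hbar$ over $[s-2,s+2]$ lies in the tubes over $[s-1,s+1]$.

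The heights $s$ at which this energy is at least $\hbar$ are covered by a bounded number of intervals of bounded length. Mark one point in each, together with the finite ends of the cylinders, and mark an arbitrary point in any cylinder still unmarked. Pass to a subsequence and merge marks which stay a bounded distance apart. By Lemma \ref{lem:degree}, after trimming, each tube contains either nothing or a single cluster. The last statement of Lemma \ref{lem:three}, with $\mu=0$, gives \eqref{eq:decay}. So we have a decomposition.

Cutting an interval amounts to adding marks. By \eqref{eq:dichotomy} we may therefore assume that all clusters are tame or steep. We claim that if some cluster has degree at least two, then after trimming some such cluster is tame.

We may suppose that all such clusters are steep. Let $\epsilon_k(R)$ be the maximum of $D(I_R)$ over them, and fix a large $R_0$. For $R\ge R_0+3$, Proposition \ref{prop:mass} bounds the mass of $u_k^{-1}(\cK(R+5))$ at all levels $\epsilon\ge\epsilon_k(R)$. Here we use that $D=0$ for trimmed clusters of degree one. At each finite end of each cluster, measure $s$ from that end and apply Proposition \ref{prop:doubling} to the intervals $[R,R+1]\subset[R_0,R+5]$. We obtain
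\[
\epsilon_k(R_0+3)\le C(R)\,\epsilon_k(R).
\]
Pass to a subsequence along which $D(I_R)/\epsilon_k(R_0+3)$ converges for every cluster and every integer $R$. The limits are non-increasing in $R$, and there are finitely many clusters. So for one cluster all the limits are positive. By Proposition \ref{prop:rate} that cluster is tame after trimming, which proves the claim.

Split this cluster by Proposition \ref{prop:split}. The pieces remain separated from the other clusters. Cut the new intervals further, so that all clusters are again tame or steep. Define the \emph{defect} of an interval to be the sum of $m-1$ over its clusters. We have replaced one interval by finitely many intervals of strictly smaller defect. Thus the list of the numbers of intervals of each defect, read from the largest defect down, decreases lexicographically. After finitely many repetitions every cluster has degree one, and Proposition \ref{prop:topology} applies.
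\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:center}}
\begin{proof}
Put $d=r/10$. We write $a\lesssim b$ for $a\le Cd^{-N}b$, where $N$ is a universal exponent. Integral norms are taken on unit disks, uniformly in the disk.

By \eqref{eq:structure}, the graph of $f+h$ is holomorphic exactly when $h$ solves a first order equation whose linear part is
\[
\mathbf L_fh=i\big(dh\circ j_f-I_f\,dh-(q_fh)\,dw\big)(\partial_s),
\]
and whose remainder is quadratic in $(h,dh)$. We have $\mathbf L_0=\mathbf L$. By non-degeneracy, $\mathbf L$ has an inverse on $P$-periodic functions whose kernel decays exponentially in $s$. So $\mathbf L$ is an isomorphism $C^{2,1/2}\to C^{1,1/2}$, and also between the uniformly local spaces $L^{3/2}\to W^{-1,3/2}$. Extend the coefficients of $\mathbf L_f$ to all $s$, keeping them close to those of $\mathbf L$. Then $\mathbf L_f$ is invertible between the same spaces.

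We claim that $\langle y\rangle$ nearly solves the linear equation. Let $\varphi$ be a test one-form on the $w$-plane. Push-forward commutes with $d$, and $\varphi\wedge(\psi\circ j)=-(\varphi\circ j)\wedge\psi$ on any Riemann surface. So \eqref{eq:structure} gives
\begin{align*}
m\int\varphi\wedge(d\langle y\rangle\circ j_f)&=-\int_A(\varphi\circ j_f)\wedge dy\\
&=\int_A\varphi\wedge\big(I_f\,dy+(q_fy)\,dw\big)+O\Big(\int_A|\varphi|\,(|y|^2+|dy|^2)\Big).
\end{align*}
By \eqref{eq:cacc}, over $I_d$ the distribution $\mathbf L_f\langle y\rangle$ is thus a measure of mass $\lesssim\eta^2$. Measures lie in $W^{-1,3/2}$. Hence over $I_d$ there is an $h$ with
\[
\mathbf L_fh=0,\qquad\|\langle y\rangle-h\|_{L^1}\lesssim\eta^2 .
\]
Since $\|\langle y\rangle\|_{L^1}\le C\eta$, interior estimates give $\|h\|_{C^{2,1/2}}\lesssim\eta$ over $I_{2d}$. So $h$ solves the non-linear equation up to an error $\lesssim\eta^2$. If $\alpha$ is small, the contraction principle gives an exact solution $f'$ over $I_{2d}$ with $\|f'-f-h\|_{C^{2,1/2}}\lesssim\eta^2$. Interior estimates give $\|f'-f\|_{C^4}\lesssim\eta$ over $I_{3d}$.

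Now put $y'=z-f'$, so that $|y'|\lesssim\eta$ and $\|\langle y'\rangle\|_{L^1}\lesssim\eta^2$. Let $B$ be a disk of radius $2d$ centered at a height $s\in I_r$. On a regular fiber with exactly $m$ points we have $|y'|\le|\langle y'\rangle|+D$. On any other regular fiber, a definite fraction of the points are orientation reversing, and at such points $|dy'|\ge c$ by \eqref{eq:jac}. Therefore \eqref{eq:jac} and \eqref{eq:cacc} give
\[
\int_{A|_B}|y'|\le Cd^2D([s-r,s+r])+C\int_B|\langle y'\rangle|+C\sup|y'|^3 .
\]
Apply Lemma \ref{lem:mean} on $B$. All three assertions follow once $\alpha$ is small compared with $1/N$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rate}}
We need a weighted inequality whose hypothesis is only linear in the slope of the weight.

\begin{lemma}[Carleman inequality]\label{lem:carleman}
Let $\chi(s)$ have compact support. Suppose that on this support a center satisfies $\|f\|_{C^2}\le\varepsilon$, and a weight $\phi(s)$ satisfies $\phi''\ge C\varepsilon(1+|\phi'|)$ with $C$ large. Then, integrating over one period of $A$,
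\[
\int\chi^2\phi''e^{2\phi}|y|^2\le C\int e^{2\phi}|y|^2\Big(\chi'^2+\chi^2(1+\phi'^2+\phi'')(|y|^2+|dy|^2)\Big).
\]
\end{lemma}
\begin{proof}
Put $\vartheta=-ds\circ j_f$ and $\tilde y=\frac12(1-iI_f)y$. Then $\vartheta=dt+O(\varepsilon)$ in $C^1$, and the matrix $\frac12(1-iI_f)$ intertwines $I_f$ with $i$. So \eqref{eq:structure} gives
\[
|(ds+i\vartheta)^{0,1}|\le C(|y|+|dy|),\qquad|(\nabla\tilde y)^{0,1}|\le C|y|\,(\varepsilon+|y|+|dy|).
\]
Take $\cD=\nabla+i\phi'\vartheta$ and $Y=\chi e^\phi\tilde y$. Then
\[
\cD Y=\chi e^\phi\big(\nabla\tilde y+\phi'(ds+i\vartheta)\tilde y\big)+e^\phi\tilde y\,d\chi ,
\]
and the curvature is $\mathcal F=(i\phi''+O(\varepsilon|\phi'|))\,ds\wedge\vartheta$. Integrating \eqref{eq:stokes} gives $\int\omega_0(Y,\mathcal FY)\le\int|(\cD Y)^{0,1}|^2$. Bound the left side from below using \eqref{eq:jac}, and absorb the terms containing $\varepsilon$.
\end{proof}

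\begin{proof}[Proof of Proposition \ref{prop:rate}]
Replacing $w$ by $-w$ if necessary, assume that $A$ is $\mu_0$-falling with $\mu_0>0$. Since $D$ is bounded, the left end of $I$ is finite, and we put it at $0$. With $\epsilon_k=D(I)$ we have
\begin{equation}\label{eq:steep}
D(s)\le Ce^{-\mu_0s}\epsilon_k .
\end{equation}
Choose finite $b_k\to\infty$, at most half the length of $I$. For $s\ge1$, let $\eta_k(s)$ be the infimum of the widths of centers over $[s,b_k-s]$. This is non-increasing in $s$, and by Corollary \ref{cor:center}
\begin{equation}\label{eq:etaD}
\tfrac12D([s,b_k-s])\le\eta_k(s)\le CD([s-1,b_k]).
\end{equation}
Pass to a subsequence along which $\eta_k/\epsilon_k$ converges pointwise, and call the limit $e^{-h}$. By the hypothesis and \eqref{eq:steep}, the function $h$ is finite. We will show that
\begin{equation}\label{eq:liminf}
\liminf_{s\to\infty}h(s)/s<\infty .
\end{equation}
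This suffices. Indeed, choose a positive $\mu\notin\Sp$ larger than this limit. If the turning points for $\mu$ were unbounded, then \eqref{eq:steep} and \eqref{eq:etaD} would give $e^{-h(s)}\le Ce^{-\mu s}$. So they are bounded, and $A$ is $\mu$-rising after trimming.

Suppose that $h(s)/s\to\infty$. Let $\psi(s)=s-\sqrt s$. For each $\tau$, choose $s_\tau\ge4$ at which $\tau\psi-h$ is within $1$ of its supremum on $[4,\infty)$. Since $h$ is finite, $s_\tau\to\infty$ as $\tau\to\infty$. For large $\tau$ we have $\tau\psi(s_{2\tau})-h(s_{2\tau})\le\tau\psi(s_\tau)$. If $h(s_\tau)<\tau^{9/10}s_\tau$ for all large $\tau$, it would follow that
\[
(1-4\tau^{-1/10})\,\psi(s_{2\tau})\le\psi(s_\tau),
\]
and $s_\tau$ would be bounded along powers of two. So there are arbitrarily large $\tau$ for which $s_*=s_\tau$ satisfies $h(s_*)\ge\tau^{9/10}s_*$.

Fix such a $\tau$, and then take $k$ large. Below, $o(\cdot)$ refers to $\tau\to\infty$. Put
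\[
\delta=\eta_k(s_*),\qquad\ell=\tau^{-1/5}s_*,\qquad\nu=\tfrac1{16}\tau s_*^{-3/2},\qquad\phi_0=\tau\big(\psi-\psi(s_*)\big).
\]
Since $|\log\delta|\ge\tau^{9/10}s_*-1$, both $e^{\tau\ell}$ and $\tau s_*$ are at most $\delta^{-o(1)}$. On the other hand, $\nu\ell^2=\frac1{16}\tau^{3/5}s_*^{1/2}$ is much larger than $\log(\tau s_*)$. By the choice of $s_*$ and the monotonicity of $\eta_k$,
\begin{equation}\label{eq:profile}
\eta_k(s)\le C\delta e^{-\phi_0(s)}\qquad\text{for }|s-s_*|\le3\ell .
\end{equation}

Take a center over $[s_*-3\ell,\,b_k-s_*+3\ell]$ whose width $\eta$ is within a factor two of the infimum. Then $\delta\le\eta\le\delta^{1-o(1)}$. Let $f'$ be given by Proposition \ref{prop:center}, and put $y=z-f'$. By \eqref{eq:etaD} and \eqref{eq:profile},
\[
|y|\le C\delta e^{-\phi_0}\qquad\text{for }|s-s_*|\le2\ell .
\]
On this range $\|f'\|_{C^2}\le Ce^{-cs_*}$, by \eqref{eq:decay} and interpolation. The weight $\phi=\phi_0-\nu(s-s_*)^2$ has $\phi''\ge\nu$ and $|\phi'|\le2\tau$ there, so Lemma \ref{lem:carleman} applies. Let $\chi$ equal one for $|s-s_*|\le\ell/2$ and vanish for $|s-s_*|\ge\ell$. On the support of $\chi'$ we have $e^\phi|y|\le C\delta e^{-\nu\ell^2/4}$. By \eqref{eq:cacc} the quartic terms contribute at most $\delta^{4-o(1)}$. Hence
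\[
\int\chi^2e^{2\phi}|y|^2\le(\tau s_*)^C\,\delta^2e^{-\nu\ell^2/2}.
\]
For $s_*-2/\tau\le s\le s_*+\ell/4$ we have $e^{2\phi}\ge ce^{-\nu\ell^2/8}$. So Lemma \ref{lem:mean}, with $r=1/\tau$, gives $|y|=o(\delta)$ for $s_*\le s\le s_*+\ell/5$.

The same bound holds for $s_*+\ell/5\le s\le b_k-s_*$, by Proposition \ref{prop:center}(3). Indeed, $D\le2\eta_k(s_*+\ell/6)=o(\delta)$ on $[s_*+\ell/6,\,b_k-s_*-\ell/6]$, and to the right of this interval we use \eqref{eq:steep} with $k$ large. Finally,
\[
\|f'\|_{C^4}\le\epsilon_1-\sqrt\eta+\eta^{3/4}\le\epsilon_1-\sqrt{\delta/4}.
\]
So $f'$ is a center of width $\delta/4$ over $[s_*,b_k-s_*]$. This contradicts the definition of $\delta$, and proves \eqref{eq:liminf}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:split}}
\begin{proof}
For integers $j$ put $D_j=D([j,j+L])$ with $L$ large, and $d_j=\dist(j,\partial I)$. By tameness, consecutive $D_j$ are comparable. Corollary \ref{cor:center} gives centers $f_j$ over $[j-4,j+4]$ with
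\[
|z-f_j|\le CD_j,\qquad\|f_j\|_{C^4}\le Ce^{-cd_j},\qquad\|\langle z\rangle-f_j\|_{L^1}\le CD_j^{7/6}.
\]
By elliptic estimates, $\|f_j-f_{j+1}\|_{C^1}\le CD_j^{7/6}$ over $[j-2,j+3]$. Patch the $f_j$ by a partition of unity to obtain $f$, and put $y=z-f$.

Fix $\mu\in\R$. Put $Y=e^{\mu s}y$, $G_j=e^{\mu j}D_j$ and $\cD=\nabla+i\mu\,dt$. Let $A_j$ be one period of $A$ over $[j,j+1]$. By \eqref{eq:structure}, \eqref{eq:cacc} and \eqref{eq:decay},
\begin{equation}\label{eq:ej}
e_j:=\int_{A_j}|\cD Y|^2\le CG_j^2,\qquad\int_{A_j}|(\cD Y)^{0,1}|^2\le Ce^{-cd_j}G_j^2 .
\end{equation}

\emph{Step 1: decay of $e_j$.} By the co-area formula, each $A_j$ has a regular slice $\Gamma$, on which $s$ is constant, with length at most $C$ and $\int_\Gamma|\cD Y|^2\le Ce_j$. Modulo the period, $\Gamma$ is a union of closed curves. The holonomy of $\cD$ around each of them is one of finitely many powers of a fixed matrix, up to a bounded conjugation. So along each component $\Gamma'$ there is a single-valued parallel section $Y_0$ with $|Y-Y_0|\le C\int_{\Gamma'}|\cD Y|$. Since $\omega_0(Y_0,\cD Y)$ is exact, it follows that
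\[
\Big|\int_\Gamma\omega_0(Y,\cD Y)\Big|\le C\Big(\int_\Gamma|\cD Y|\Big)^2\le Ce_j .
\]
Fix $j$ with $d_j$ large. Let $\mathcal E(R)=\sum_{|l-j|<R}e_l$, and let $\overline G_j$ be the maximum of $G_l$ for $|l-j|\le d_j/2$. Integrating \eqref{eq:stokes} between two such slices gives, for $R\le d_j/2$,
\[
\mathcal E(R)\le C\big(\mathcal E(R+1)-\mathcal E(R)\big)+Ce^{-cd_j}\overline G_j^2 .
\]
Iterating this inequality and using \eqref{eq:ej}, we find a $c_\mu>0$ with
\begin{equation}\label{eq:edecay}
e_j\le Ce^{-4c_\mu d_j}\overline G_j^2 .
\end{equation}
The same $c_\mu$ works on every subinterval, if $d_j$ is measured from the ends of that subinterval.

\emph{Step 2: choice of $\mu$.} Choose $\mu_0<\dots<\mu_N$ outside $\Sp$ such that $A$ is $\mu_0$-falling and $\mu_N$-rising, and such that each $[\mu_i,\mu_{i+1}]$ lies in some interval $(\mu-c_\mu,\mu+c_\mu)$. This is possible by compactness. Cut at all the corresponding turning points, and consider one of the resulting intervals. There $A$ is $\mu_i$-falling and $\mu_{i+1}$-rising for some $i$. For the corresponding $\mu$ we have $G_l\le Ce^{c_\mu|l-j|}G_j$. So \eqref{eq:edecay} becomes
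\begin{equation}\label{eq:edecay2}
e_j\le Ce^{-2c_\mu d_j}G_j^2 .
\end{equation}

\emph{Step 3: the sheets do not drift.} Suppose $d_{j_k}\to\infty$. Translate by $j_k$ and divide $Y$ by $G_{j_k}$. By Lemma \ref{lem:rescale} and \eqref{eq:edecay2}, a subsequence converges to a sum of $m$ graphs of $\cD$-parallel sections. These have period $m!P$, and they are not all equal, by the definition of $D_j$. We show that the limit does not depend on the choice of $j_k$.

Let $x$ be the parallel transport of $Y$ to $t=0$. Fix $\chi\ge0$ with integral one and support in the unit square. For Lipschitz $g:\C^{n-1}\to\R$ put
\[
\nu_j(g)=\int_Ag(x)\,\chi(s-j,t)\,ds\wedge dt .
\]
The difference of two consecutive forms $\chi(s-j,t)\,ds\wedge dt$ has a compactly supported primitive. So Stokes' theorem and \eqref{eq:edecay2} give
\begin{equation}\label{eq:drift}
|\nu_{j+1}(g)-\nu_j(g)|\le C\operatorname{Lip}(g)\,e^{-c_\mu d_j}G_j .
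\end{equation}
By our description of the limits, $\nu_j(|\cdot|)$ is comparable to $G_j$ after trimming. The factors $e^{-c_\mu d_j}$ are summable. Hence \eqref{eq:drift} shows that all the $G_j$ are comparable to a single number $G$, depending on $k$. It then shows that $\nu_j(g(\cdot/G))$ varies by at most $C\operatorname{Lip}(g)e^{-c_\mu R}$ over the range $d_j\ge R$. The limits of these numbers determine the parallel sections and their multiplicities. So, along a subsequence, $Y/G$ has the same limit for every choice of $j_k$ with $d_{j_k}\to\infty$.

The distinct graphs in this limit are periodic and disjoint, so they are a positive distance apart. After trimming, $Y/G$ lies everywhere within a small fraction of this distance of one of them. This partitions $A$ into at least two neck clusters of period $m!P$. They are separated, with the centers $f_j$ and with $\delta=cD_j$.
\end{proof}

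\subsection{Proof of Proposition \ref{prop:doubling}}
\begin{proof}
Suppose that $D(I_3)/\epsilon_k\to\infty$. Then $\epsilon_k\to0$, and we first show that $D(I_1)\to0$. Take a limit cycle of the $A_k$. A generic fiber of this cycle over $I'$ is a single point, because each of its points is approximated by points of $A_k$ in the same fiber. So one component has degree one and any other has degree zero. By Lemma \ref{lem:degree}, the limit is a multiple of a single graph over $I_{1/2}$. Thus $D(I_1)\to0$.

\emph{Step 1: an exponential limit.} Apply Corollary \ref{cor:center}(1) over $I_1$, to obtain $I^*\supset I_2$ and $\eta\to0$. Let $\ell$ be the piecewise linear function on $I^*$ which vanishes at the ends and has its peak, of height one, at the midpoint of $I'$. Choose $N=N_k\to\infty$ so slowly that $N\le\log|\log\eta|$ and $\max(D\ell^N)/\epsilon_k\to\infty$. Let $s_*$ maximize $D\ell^N$, and put $\delta=D(s_*)$. Then $\delta>\epsilon_k$, so $s_*\notin I'$. Also
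\[
\delta\,\ell(s_*)^N\ge\eta^{3/2}\big(c/|\log\eta|\big)^N\ge\eta^{8/5}.
\]
Hence $\delta\ge\eta^{8/5}$, and the number $r=\ell(s_*)/(N|\ell'(s_*)|)$ tends to zero more slowly than any power of $\eta$. By maximality,
\[
D(s_*+r\hat s)\le\delta\,(1\pm\hat s/N)^{-N}
\]
for bounded $\hat s$, where the sign is that of $\ell'(s_*)$.

Take the center given by Proposition \ref{prop:center}, and rescale by $r$ and $\delta$ about a fiber of diameter $\delta$. By Lemma \ref{lem:rescale} we obtain a complex analytic cycle over the whole plane, on which $|\hat y|\le Ce^{\mp\hat s}$. Redefine $\hat w$ to be the complex linear coordinate with real part $\pm\hat s$. Then $e^{\hat w}\hat y$ is bounded and holomorphic on a finite branched cover of $\C$, so it is constant on each component. The limit is therefore a sum of graphs $\hat y=c_ie^{-\hat w}$ with multiplicities $m_i\ge1$. At least two of the $c_i$ are distinct.

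\emph{Step 2: its mass is infinite.} Near the diagonal of $M\times M$, use the coordinates $(\hat w,v,\hat y,\hat y')$, where primes refer to the second factor and $v=(w'-w)/\delta$. Put $\theta=|dy|+|dy'|$. On $A\times A$, the two real components of $dv$ have size at most $C/\delta$. The differentials of the other coordinates have size at most $C(r^{-1}+\theta/\delta)\le C/\delta$. So the rescaled volume density is at most $C\delta^{-2}(r^{-2}+\theta^2\delta^{-2})$.

On a compact set in these coordinates, the two points of a pair are within $C\delta$ of each other. Hence \eqref{eq:mono} and \eqref{eq:cacc} show that the rescaled products $A\times A$ have locally bounded volume. They subconverge to a closed current supported on the disjoint submanifolds
\[
Z_{ij}=\{\hat y=c_ie^{-\hat w},\ \hat y'=c_je^{-\hat w}\}.
\]
By the constancy theorem the limit is a combination of the $Z_{ij}$. The coefficient of $Z_{ij}$ is the local degree of the projection to $(\hat w,v)$, namely $m_im_j$.

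In these coordinates $\Omega\to0$, and $\sigma/\delta$ converges in $C^1_{loc}$ to an injective linear function $\Lambda(v,\hat y'-\hat y)$. So $\Theta_\delta$ converges to the pull-back of a Fubini--Study form by $[1:\Lambda]$. The map $\Lambda$ is complex linear in $v$, and it is complex linear in its second argument modulo the $v$-line. So on $Z_{ij}$ with $c_i\ne c_j$, after translating $v$ by a function of $\hat w$, the map $[1:\Lambda]$ becomes
\[
(\hat w,v)\mapsto[1:ve_1+e^{-\hat w}e_2]
\]
with $e_1,e_2$ linearly independent over $\C$. This is an infinite covering of a dense open subset of a projective plane, so its volume is infinite. Since $\Theta_\delta^2\ge0$, the masses at level $\delta\ge\epsilon_k$ are unbounded, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mass}}
\begin{proof}
Let $\chi$ be a cut-off function equal to one on $\cK(R)$ and supported in $\cK(R+1)$. Put $F(x,x')=\chi(x)\chi(x')$. We have $|\beta|\le C\rho^{-1/2}$, which has bounded integral over the part of $S\times S$ in the support of $F$, by \eqref{eq:mono}. So Stokes' theorem gives $\int F\,d\beta\wedge\Omega=O(1)$, and then
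\[
\int_{S\times S}F\,\Theta_\epsilon^2=-\int_{S\times S}dF\wedge\beta\wedge d\beta+O(1).
\]
By Lemma \ref{lem:positive} it suffices to bound the last integral. Pairs of points at a definite distance contribute a bounded amount. The remaining pairs lift to finitely many sets $A\times A'$, where $A$ and $A'$ are clusters in one tube, restricted to a bounded rectangle in the $w$-plane.

For each such set there are a center $f$ and a number $\delta>0$ with
\begin{equation}\label{eq:collar}
|y|\le C\delta\ \text{ on }A\cup A',\qquad\rho\ge c\big(\delta^2+\dist(x,x')^2\big)\ \text{ on }A\times A'.
\end{equation}
If $A=A'$, take $\delta=\epsilon$ and use Corollary \ref{cor:center} or Lemma \ref{lem:degree}. If $A\ne A'$, take the larger of $\epsilon$ and the number in the definition of separation. With $\theta=|dy|+|dy'|$ as before, \eqref{eq:cacc} bounds the $L^2$ norm of each summand of $\theta$ by $C\delta$.

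Split $TM$ into the complex line spanned by $\partial_s+\partial_sf$ and its orthogonal complement, and denote the second component by $\perp$. In coordinates, $\sigma=x'-x+O(\rho)$ and $\widetilde\nabla\sigma(\xi,\xi')=\xi'-\xi+O(\rho^{1/2})$. So on $A\times A'$,
\[
|\sigma^\perp|\le C(\delta+\rho),\qquad|(\widetilde\nabla\sigma)^\perp|\le C(\theta+\rho^{1/2}).
\]
Write $\beta_0=\langle i\sigma,\widetilde\nabla\sigma\rangle$, so that $\beta\wedge d\beta=\rho^{-2}\beta_0\wedge d\beta_0$. Up to a curvature term of size $O(\rho^{3/2})$, the form $\beta_0\wedge d\beta_0$ is linear in $\sigma$ and cubic in $\widetilde\nabla\sigma$. The term which involves only the first component vanishes, since it is a three-form built from two real one-forms. Every other term is bounded by $C|\sigma||(\widetilde\nabla\sigma)^\perp|^2$ or by $C|\sigma^\perp||(\widetilde\nabla\sigma)^\perp|$. Therefore
\[
|\beta\wedge d\beta|\le C\big(\rho^{-1/2}+(\delta+\theta^2)\rho^{-3/2}+\delta\theta\rho^{-2}\big).
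\]
By \eqref{eq:mono} and \eqref{eq:collar}, the integrals of $\rho^{-1/2}$, $\rho^{-3/2}$ and $\rho^{-2}$ over either factor are at most $C$, $C\delta^{-1}$ and $C\delta^{-2}$ respectively. Together with the $L^2$ bound on $\theta$, this gives $\int_{A\times A'}|\beta\wedge d\beta|\le C$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:topology}}
\begin{proof}
Fix $R$ large, and let $\Sigma=u_k^{-1}(\cK(R))$. By Lemma \ref{lem:degree}, outside $\cK(R-5)$ the lifted curve is a union of disjoint graphs with small $C^4$ norm. So $S_k$ is obtained from the compact surface $\Sigma$ by attaching a bounded number of annuli and conformally punctured disks, and these contain no singular points. The number of components of $\Sigma$ is bounded, by \eqref{eq:mono}. It remains to bound $-\chi(\Sigma)$ and the number of singular points. We fix $k$.

We first make the curve immersed. Around the singular points $p$, choose disjoint closed coordinate disks $\{|\zeta|\le1\}$, and choose pairwise linearly independent vectors $a_p\in\C^2$. Let $\gamma:S_k\to\C^2$ be supported in these disks, and equal to $a_p\zeta$ for $|\zeta|\le1/2$. The form $d\gamma\circ j-i\,d\gamma$ is supported on annuli of non-singular points. It is therefore the pull-back of a $J$-antilinear $\C^2$-valued one-form $\varphi$ on $M$, supported near their images. The map $\tilde u=(u_k,\tau\gamma)$ is holomorphic for the almost complex structure
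\[
(\xi,v)\mapsto(J\xi,\ iv+\tau\varphi(\xi))
\]
on $M\times\C^2$, which tends to the product structure as $\tau\to0$. For $\tau>0$ the map $\tilde u$ is an immersion. It identifies the same pairs of points as $u_k$, and the two tangent lines at each such pair are distinct. Nothing has changed near $\partial\cK(R)$. So for small $\tau$, the proof of Proposition \ref{prop:mass} bounds the mass of $\tilde u|_\Sigma$ at every level $\epsilon$, by a constant independent of $k$, $\tau$ and $\epsilon$.

Now let $\epsilon\to0$. Near a pair $p\ne q$ with the same image, rescale by $\epsilon$. Then $\sigma/\epsilon$ converges to an injective complex linear map on $\C^2$, so the pair contributes $4\pi^2$ to the mass.

Near the diagonal, parameterize pairs by $(p,\exp_p\epsilon v)$ with $v\in T_p\Sigma$. Then $\sigma/\epsilon\to d\tilde u(v)$. Let $\vartheta$ be the angular form of the connection which $\widetilde\nabla$ induces on $T\Sigma$. Thus $d\vartheta=-\kappa$, where $\kappa$ is the curvature form. With $b=|v|^2/(1+|v|^2)$, we have on compact subsets of $T\Sigma$
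\[
\Theta_\epsilon^2\to\big(d(b\vartheta)+2K\dA\big)^2=2\,db\wedge\vartheta\wedge(2K\dA-b\kappa).
\]
The limit is non-negative, and its fiber integral is $2\pi(4K\dA-\kappa)$. The rest of $\Sigma\times\Sigma$ contributes non-negatively. We conclude that
\[
4\pi^2\,\#\{(p,q):p\ne q,\ u_k(p)=u_k(q)\}+2\pi\int_\Sigma(4K\dA-\kappa)\le C .
\]
This bounds the number of non-injective points. The boundary of $\Sigma$ has bounded length and curvature, so the Gauss--Bonnet formula bounds $-\chi(\Sigma)$.

Finally, at a critical point $du_k$ vanishes to some finite order $l\ge1$; see the local model in \cite[Section 2]{Fi11}. By Stokes' theorem in the frame $\partial_\zeta$, the integral of $-\kappa$ over a disk around this point tends to $2\pi l$ as first $\tau$ and then the radius tend to zero. Since $4K\dA-\kappa\ge0$, the number of critical points is bounded as well.
\end{proof}

\end{document}
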